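\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assume}[thm]{Assumption}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Dimension of the accumulation set of roots]
{Hausdorff dimension of the accumulation set of roots for Coxeter groups of arbitrary signature}
\author{Claude}
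\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F55, 28A80; Secondary 22E40, 37C45}

\begin{abstract}
We determine the Hausdorff dimension of the set of accumulation points of normalized roots
for every infinite irreducible Coxeter group of rank at least three with a nondegenerate bilinear form,
whatever its signature. It equals the critical exponent of Falconer's singular value series.
The main step is a dimension formula for Furstenberg measures which holds in every dimension.
It also determines the Hausdorff dimension of the limit set of every Zariski dense
projective Anosov subgroup of $\SL_n(\R)$.
\end{abstract}

\maketitle

\section{Introduction}

The directions of the roots of an infinite Coxeter group accumulate on a compact set $E$, which is usually a fractal.
Its study was begun by Hohlweg, Labb\'e and Ripoll \cite{HLR}.
For bilinear forms of signature $(n-1,1)$, the set $E$ was described by Higashitani, Mineyama and Nakashima \cite{HMN},
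and independently by Dyer, Hohlweg and Ripoll \cite{DHR}.
In that case $E$ is the limit set of a Kleinian group \cite{HPR},
and Sullivan's theorem \cite{Su} expresses its Hausdorff dimension as the growth rate of the group.
Kleinian groups are the guiding model of \cite{HMN}, and \cite{DHR} asks how much of their theory survives in other signatures,
where the action is no longer conformal. This paper extends the dimension formula to every signature.

Let $(W,S)$ be a Coxeter system of rank $n$ with exponents $m_{ij}$,
and let $V$ be a real vector space with basis $\Delta=\{\alpha_1,\ldots,\alpha_n\}$.
Let $B$ be a symmetric bilinear form with $B(\alpha_i,\alpha_j)=-\cos(\pi/m_{ij})$ if $m_{ij}<\infty$,
and $B(\alpha_i,\alpha_j)\le -1$ otherwise.
The reflections $s_\alpha(v)=v-2B(\alpha,v)\alpha$ realize $W$ as a discrete group of isometries of $B$.
The {\em roots} are the elements of $W(\Delta)$. They lie in $\pm V^+$, where $V^+$ is the closed cone spanned by $\Delta$.

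Suppose that $W$ is infinite and irreducible and that $B$ is nondegenerate.
The Perron--Frobenius theorem gives an interior point $o$ of $V^+$ with $B(o,\alpha)<0$ for all $\alpha\in\Delta$. Put
$$|v|_1=-B(o,v),\qquad V_1=\{v:|v|_1=1\},\qquad \widehat Q=\{x\in V_1:B(x,x)=0\}.$$
Then $E$ is the set of accumulation points of the normalized roots $\rho/|\rho|_1$. It is contained in
$$E^*=\{x\in\widehat Q: wx\in V^+\text{ for all }w\in W\}.$$
The description in \cite{HMN,DHR} says that $E=E^*$ in signature $(n-1,1)$.

Let $\sigma_0(g)\ge\cdots\ge\sigma_{n-1}(g)$ be the singular values of $g\in \mathrm{GL}(V)$.
Away from a repelling hyperplane, $g$ maps a ball of the projective space to an ellipsoid with axes of size $\sigma_i/\sigma_0$.
Following Falconer \cite{Fa}, for an integer $k\ge0$ and $k<s\le k+1\le n-1$ we put
$$\varphi^s(g)=\frac{\sigma_1(g)}{\sigma_0(g)}\cdots\frac{\sigma_k(g)}{\sigma_0(g)}
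\left(\frac{\sigma_{k+1}(g)}{\sigma_0(g)}\right)^{s-k}.$$
The {\em affinity exponent} $s(\Gamma)$ of a discrete group $\Gamma$ is the infimum of those $s$
for which $\sum_{g\in\Gamma}\varphi^s(g)<\infty$. It is $n-1$ if there is no such $s$.
The natural replacement for Sullivan's theorem is a positive answer to the following.

\begin{prob}\label{problem}
Is the Hausdorff dimension of the limit set equal to the affinity exponent?
\end{prob}

Our main result answers this for root systems.

\begin{thm}\label{main}
Let $W$ be an infinite irreducible Coxeter group of rank $n\ge3$, and let $B$ be nondegenerate, of any signature. Then
$$\dim_H E=\dim_H E^*=s(W).$$
\end{thm}

The group need not be word hyperbolic, and affine subsystems are allowed.
Most of the proof does not use reflections, and it gives a second answer to Problem \ref{problem}.
A finitely generated subgroup of $\SL_n(\R)$ is {\em projective Anosov} if $\sigma_1/\sigma_0$ decays exponentially in the word length.
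Its limit set is the closure of the set of attracting lines of its proximal elements.

\begin{thm}\label{anosov}
For every $n\ge2$, the limit set in $\PP(\R^n)$ of a Zariski dense projective Anosov subgroup $\Gamma\subset\SL_n(\R)$
has Hausdorff dimension $s(\Gamma)$.
\end{thm}

\begin{rem}
The upper bound in Theorem \ref{anosov} is due to Pozzetti, Sambarino and Wienhard \cite{PSW},
who also treated limit sets which are Lipschitz spheres.
The case $n=3$ is due to Li, Pan and Xu \cite{LPX}, with the variational principle of \cite{JLPX}.
See \cite{St,Ya} for recent work on special classes of Anosov groups.
The analogous formula for self-affine sets was proved in the plane by B\'ar\'any, Hochman and Rapaport \cite{BHR,HR},
and in $\R^3$ by Rapaport \cite{R2} and Morris and Sert \cite{MS}.
We know of no earlier proof of Theorem \ref{anosov} for $n\ge4$, or of Theorem \ref{main} for general signature.
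\end{rem}

\begin{rem}
Several ideas are borrowed. Comparing the entropy of a measure with that of a family of maps goes back to Hochman \cite{Ho} and \cite{BHR}.
Asking whether a point determines the orientation of the cylinders through it comes from \cite{HR},
and induction over subsets of coordinates appears in \cite{R3}.
In higher dimension a new case arises: the point may determine a part of the orientation, but not all of it.
We exclude this case in Section \ref{undetermined}, by adjoining further coordinates of the flag variety to the induction.
Section \ref{determined} proves the entropy growth which these extra coordinates require,
using a central limit theorem and no inverse theorem.
\end{rem}

The paper is organized as follows. Section \ref{prelim} contains preliminaries,
and Section \ref{upper} proves the upper bound in Theorem \ref{main}.
In Section \ref{measures} we state the formula for Furstenberg measures (Theorem \ref{measure})
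and reduce it to Proposition \ref{key}, which is proved in Sections \ref{undetermined} and \ref{determined}.
Section \ref{lower} completes the proofs of Theorems \ref{main} and \ref{anosov}.

\section{The normalized action and proximal elements}\label{prelim}

\begin{assume}
We work in one of two settings.
\begin{itemize}
\item[(a)] $G=\SO(V,B)$, where $B$ has signature $(p,q)$ with $p\ge2$ and $q\ge1$. We put $r=\min(p,q)$ and $m=\min(q-1,p-2)$.
\item[(b)] $G=\SL(V)$. We put $r=n$ and $m=n-1$.
\end{itemize}
For Theorem \ref{main} we use {\em (a)} with $\Gamma=W\cap G$. For Theorem \ref{anosov} we use {\em (b)}.
\end{assume}

In Theorem \ref{main} we have $p\ge2$, because the form on any three simple roots has at least two positive eigenvalues.
The group $W\cap G$ is Zariski dense in $G$ by \cite{BH}; see \cite{ADLM} for forms with entries below $-1$.
In setting (a) we have $2m+3\le n$. We use there a Euclidean norm with an orthonormal basis in which $B$ is diagonal with entries $\pm1$.
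Then $\sigma_k\sigma_{n-1-k}=1$, and $\sigma_k=1$ for $r\le k<n-r$.
The symbols $\lesssim$ and $\asymp$ denote comparison up to constant factors.

\subsection{The normalized action}
The group $W$ acts on $E$ by $w\cdot x=wx/|wx|_1$. We recall from \cite[Section 2]{DHR} that $B(x,y)\le0$ for all $x,y\in E$.

We have $B(wo,\alpha)>0$ exactly when $s_\alpha w$ is shorter than $w$.
Hence $wo$ can be carried to $o$ by simple reflections $s_\alpha$, each applied to a vector $v$ with $B(v,\alpha)>0$.
Each step lowers one coordinate, so $wo\in V^+$.
Since $\|w\alpha\|\asymp|B(w^{-1}o,\alpha)|$ and $B$ is nondegenerate,
\begin{equation}\label{norm}
\|w\|\asymp\|w^{-1}o\|.
\end{equation}

\subsection{Proximal elements}
A matrix is {\em proximal} if it has a unique eigenvalue of maximal modulus, counted with multiplicity.
Let $1\le r'\le r$, and let $g_0\in\Gamma$ be such that $\wedge^kg_0$ is proximal for $k\le r'$.
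Let $\pi_k$ be its spectral projection to the top eigenline.
Let $\cS_\epsilon$ be the set of $g\in\Gamma$ such that, for each $k\le r'$, some multiple of $\wedge^kg$ is within $\epsilon$ of $\pi_k$.
The next lemma is a form of a theorem of Abels, Margulis and Soifer \cite{AMS}.

\begin{lem}\label{ams}
\begin{itemize}
\item[(i)] Finitely many translates $f\cS_\epsilon f'$ cover $\Gamma$.
Hence $\cS_\epsilon$ is Zariski dense, and $\sum_{g\in\cS_\epsilon}\varphi^s(g)=\infty$ for $s<s(\Gamma)$.
\item[(ii)] For small $\epsilon$ there is $c>0$ such that every product $g=g_1\cdots g_t$ of elements of $\cS_\epsilon$ satisfies
$\|\wedge^kg\|\ge c^t\prod_i\|\wedge^kg_i\|$ for $k\le r'$, and also $\sigma_k(g)/\sigma_{k-1}(g)\lesssim2^{-t}$ if $k<n$.
Moreover $\wedge^kg$ is proximal, and its attracting line and repelling hyperplane tend uniformly to those of $\wedge^kg_0$ as $\epsilon\to0$.
\end{itemize}
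\end{lem}
\begin{proof}
(i) Let $(M_k)$ be in the closure of the set of tuples $(\wedge^kg/\|\wedge^kg\|)_{k\le r'}$, $g\in\Gamma$.
By irreducibility of $\wedge^kV$ and Zariski density, there are $f,f'\in\Gamma$ with $\pi_k(\wedge^kf)M_k(\wedge^kf')\pi_k\ne0$ for all $k$.
Irreducibility fails only for $k=p=q$. Then $M_k$ preserves the two irreducible summands, which a reflection exchanges,
and we take $f,f'\in W\setminus\Gamma$ if necessary.
By compactness, finitely many pairs suffice, with a uniform lower bound.
For a fixed large $N$ and each $g$, one of the elements $g_0^Nfgf'g_0^N$ then lies in $\cS_\epsilon$.

(ii) Matrices close to $\pi_k$ map a small cone around its image strictly into itself,
and multiply the linear form defining $\pi_k$ by at least $1/2$ on this cone.
Their transposes behave likewise, and their second exterior powers have norm $O(\epsilon)$. The assertions follow.
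\end{proof}

If $r'=r$, the lower bound in (ii) holds for all $k\le n$, by the symmetry of the singular values in setting (a). Thus, with another $c>0$,
\begin{equation}\label{mult}
\varphi^s(g_1\cdots g_t)\ge c^t\varphi^s(g_1)\cdots\varphi^s(g_t)\qquad(g_i\in\cS_\epsilon).
\end{equation}

If $g\in W$ is proximal, then so is $g^{-1}$. Their attracting lines meet $V_1$ in points $g^+$ and $g^-$,
and the repelling hyperplane of $g$ is $(g^-)^\perp$. Applying powers of $g$ to suitable roots shows that $g^\pm\in E$.

\begin{lem}\label{extremal}
In the setting of Theorem \ref{main}, there is $g_0\in\Gamma$ such that $\wedge^kg_0$ is proximal for all $k\le r$,
and $B(e,g_0^+)<0$ for every $e\in E\setminus\{g_0^+\}$.
\end{lem}
\begin{proof}
For proximal $g$, let $\Sigma(g)$ be the span of the roots $\beta$ with $B(\beta,g^+)B(\beta,g^-)<0$. It is $g$-invariant.
The roots are unbounded and $B$ is nondegenerate, so there are roots with $B(\alpha,\beta)<-1$.
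Then $s_\alpha s_\beta$ is proximal and $\alpha\in\Sigma(s_\alpha s_\beta)$.

Choose a proximal $g_1\in\Gamma$ maximizing $\dim\Sigma(g_1)$, and form $\cS_\epsilon$ from $g_1$ with $r'=1$.
For small $\epsilon$, each $g$ in the semigroup generated by $\cS_\epsilon$ has $\Sigma(g)\supset\Sigma(g_1)$, hence equality.
This semigroup is Zariski dense and preserves $\Sigma(g_1)\ne0$, so $\Sigma(g_1)=V$.
The Jordan projections of a Zariski dense semigroup span a cone with nonempty interior \cite{Be}.
So the semigroup contains an element $g_0$ which is proximal on all $\wedge^kV$, $k\le r$.

Suppose that $e\in E\setminus\{g_0^+\}$ is orthogonal to $g_0^+$. An accumulation point $e'\in E$ of $g_0^{-t}\cdot e$ is orthogonal to both $g_0^\pm$.
From $B(s_\beta e',g_0^\pm)\le0$ we get $B(e',\beta)B(\beta,g_0^\pm)\ge0$ for every root $\beta$.
Hence $e'$ is orthogonal to $\Sigma(g_0)=V$, a contradiction.
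\end{proof}

\section{A proof of Theorem \ref{main} : the upper bound}\label{upper}

We prove $\dim_HE^*\le s(W)$. Fix $k<s\le k+1$ with $\sum_W\varphi^s<\infty$, and put
$$\psi^s(g)=\|g\|^{1+s}\varphi^s(g)=\|\wedge^{k+1}g\|^{k+1-s}\|\wedge^{k+2}g\|^{s-k}.$$

\begin{lem}\label{content}
Fix $C>0$. For $g\in\mathrm{GL}(V)$ and $T>0$, the set $\{x\in V_1\cap V^+:\|Tg^{-1}x\|\le C\}$
has $s$-dimensional Hausdorff content $\lesssim T^{-1-s}\psi^s(g)$.
\end{lem}
\begin{proof}
The set is convex. If $\ell_1\ge\ell_2\ge\cdots$ are the semiaxes of its John ellipsoid,
covering by balls of radius $\ell_{k+1}$ gives content $\lesssim\ell_1\cdots\ell_k\ell_{k+1}^{s-k}$.
Taking the exterior product of the centre and the first $d$ semiaxes gives $\ell_1\cdots\ell_d\lesssim T^{-d-1}\|\wedge^{d+1}g\|$.
\end{proof}

A {\em cusp} is a possibly empty subset $I\subset\Delta$ whose irreducible components $I_i$ are all affine.
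Write $\mathrm{span}(I_i)=\R\delta_i\oplus U_i$, where $\delta_i\in V^+$ spans the radical and $B$ is positive definite on $U_i$.
Choose isotropic vectors $\delta_i^*\perp U_i$ with $B(\delta_i,\delta_i^*)=-1$
so that the Lorentzian spaces $\mathsf L_i=\R\delta_i\oplus U_i\oplus\R\delta_i^*$ are pairwise orthogonal.
For $v=\sum v_i\in\bigoplus U_i$ and $R=(R_i)$, define isometries, trivial on $(\bigoplus\mathsf L_i)^\perp$, by
\begin{align*}
u_v&:\quad\delta_i\mapsto\delta_i,\quad v'\mapsto v'+B(v_i,v')\delta_i,\quad
\delta_i^*\mapsto\delta_i^*+v_i+\tfrac12B(v_i,v_i)\delta_i,\\
a_R&:\quad\delta_i\mapsto R_i\delta_i,\quad v'\mapsto v',\quad\delta_i^*\mapsto R_i^{-1}\delta_i^*\qquad(v'\in U_i).
\end{align*}
The translations of the affine group $W_I$ are the $u_v$ with $v$ in a lattice of $\bigoplus U_i$.

\begin{lem}\label{reduce}
Let $x\in E^*$ and $T\ge1$. There are a cusp $I$ and an element $w$, shortest in $wW_I$, with $\|w\|\lesssim T$ and
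$$Tw^{-1}x=\sum_iy_i+O(1),\qquad y_i\in\mathsf L_i,\qquad B(y_i,y_i)=O(1),\qquad\|a_R^{-1}y_i\|\lesssim R_i,$$
where $R_i^2=\max(1,T/|w\delta_i|_1)$.
\end{lem}
\begin{proof}
By \eqref{norm}, we can choose $w$ minimizing $|w^{-1}(Tx+o/T)|_1$. Put $y=Tw^{-1}x$ and $z=w^{-1}o$; both lie in $V^+$.
By minimality, $\zeta=y+z/T$ lies in the polyhedral cone $\mathcal K=\{v\in V^+:B(v,\alpha)\le0\text{ for all }\alpha\in\Delta\}$.
Also $B(\zeta,\zeta)=O(1)$.

Expand $\zeta$ in extreme generators of $\mathcal K$. Since $B\le0$ on $\mathcal K\times V^+$,
the generators whose coefficients exceed a suitable constant are isotropic and pairwise orthogonal.
An isotropic element of $\mathcal K$ is orthogonal to its support.
So an isotropic generator is the vector $\delta$ of an irreducible affine subset,
and two orthogonal ones have disjoint orthogonal supports. We obtain a cusp $I$ with
$$\zeta=\sum c_i\delta_i+O(1),\qquad c_i\ge1,\qquad|B(\zeta,\delta_i)|\lesssim1/c_i.$$
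Outside $I$, the coordinates of $y$ are $O(1)$ and those of $z$ are $O(T)$.
Let $y_i=b_i\delta_i+v_i+b_i^*\delta_i^*$ be the component of $y$ in $\mathsf L_i$.
Then $y=\sum y_i+O(1)$, $|b_i|\lesssim c_i$ and $|b_i^*|\lesssim1/c_i$.
Since $B(y,y)=0$, it follows that $B(y_i,y_i)=O(1)$ for each $i$.

Now replace $w$ by the shortest element of $wW_I$, and redefine $y$ and $z$ accordingly.
This changes neither $b_i^*$, nor $B(y_i,y_i)$, nor the coordinates outside $I$.
For $\alpha\in I_i$ the root $w\alpha$ is positive, so
\begin{equation}\label{short}
0<-B(z,\alpha)=|w\alpha|_1\lesssim|w\delta_i|_1=-B(z,\delta_i)\lesssim T.
\end{equation}
Hence the part of $z$ supported on $I_i$ is $b\delta_i+O(T)$ for some $b$.
Suppose that $b/T$ is large. Carry $z$ to $o$ as in Section \ref{prelim}.
As long as no reflection in or adjacent to $I_i$ has been used, $B(\cdot,\alpha)$ stays negative on the current vector for all such $\alpha$.
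So none is ever used, and the $I_i$-coordinates of $z$ are those of $o$, which is absurd.
Thus $z=O(T)$, and $\|w\|\lesssim T$ by \eqref{norm}.

Finally, $|wy|_1=T$. The parts of $y$ supported on the $I_i$ contribute nonnegatively to $|wy|_1$, and the rest contributes $O(T)$.
As $\|v_i\|^2\lesssim1+|b_i|$, \eqref{short} gives $|w\delta_i|_1\,(|b_i|-O(1+|b_i|^{1/2}))\lesssim T$.
Hence $|b_i|\lesssim R_i^2$ and $\|v_i\|\lesssim R_i$, as required.
\end{proof}

\begin{proof}[Proof of the upper bound]
Fix $T$ and a pair $(I,w)$ as in Lemma \ref{reduce}. Put $\mathcal N=\prod R_i^{\dim U_i}$.
Let $\mathsf K$ be the product of the rotation groups of the $\mathsf L_i$ fixing $\delta_i+\delta_i^*$.
Consider a vector in $\mathsf L_i$ of norm $\asymp R'_i\ge1$ on which $B$ is bounded.
After a rotation taken from a set of $O(R_i'^{\dim U_i})$ elements,
its coordinates along $\delta_i$, $U_i$, $\delta_i^*$ are $O(1/R_i')$, $O(1)$, $O(R_i')$.
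Letting $R_i'\in[1,R_i]$ run over powers of $2$, we find $O(\mathcal N)$ maps
$$g=w\,a_R\,\rho\,a_{R'}^{-1}\qquad(\rho\in\mathsf K)$$
such that every $x$ belonging to $(I,w)$ has $\|Tg^{-1}x\|\lesssim1$ for one of them.

We claim that, for every $d$,
\begin{equation}\label{compare}
\|\wedge^dg\|\lesssim M_d:=\sup\{\|\wedge^d(wu_v)\|:\|v_i\|\le R_i\}.
\end{equation}
The left side is comparable to a maximum of monomials in $R'$, so it suffices to bound it when $R_i'=R_i^{\pm1}$.
A rotation exchanges $\delta_i$ and $\delta_i^*$, so we may take $R'=R$.
The elements $u_vh$, where $\|v_i\|\le1$ and $h$ fixes the lines $\R\delta_i^*$, are Zariski dense in $\prod\SO(\mathsf L_i)$.
Hence $\wedge^d\rho$ is a bounded linear combination of a fixed finite set of matrices $\wedge^d(u_vh)$.
Conjugation by $a_R$ multiplies $v_i$ by $R_i$ and keeps $h$ bounded. This proves \eqref{compare}.

A polynomial map of bounded degree with supremum $1$ on a fixed product of balls has norm $\gtrsim1$ at three quarters of the points
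of any sufficiently fine lattice there, by compactness.
Apply this to $v\mapsto\wedge^d(wu_v)$ for $d=k+1,k+2$, after rescaling the set $\|v_i\|\le CR_i$ with $C$ large.
We get $\gtrsim\mathcal N$ elements $w'=wu_v\in wW_I$ with $\psi^s(w')\gtrsim\psi^s(g)$ for all our maps $g$.
By \eqref{short} they satisfy $\|w'\|\lesssim T$.

Summing over cusps and cosets, Lemma \ref{content} bounds the content of $E^*$ by a constant times
$$T^{-1-s}\sum_{\|w'\|\lesssim T}\psi^s(w')=\sum_{\|w'\|\lesssim T}(\|w'\|/T)^{1+s}\varphi^s(w').$$
This tends to $0$ as $T\to\infty$, by dominated convergence.
\end{proof}

\section{Entropy and dimension of Furstenberg measures}\label{measures}

Let $\cA\subset G$ be a finite set with a positive probability vector of entropy $h$.
Let $\PP$ be the product measure on $\cA^\Z$ and $\vartheta$ the shift.
The {\em past} of $\omega$ is $(\omega_t)_{t\le0}$, and the other letters form its {\em future}.
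Put $T_t=(\omega_1,\ldots,\omega_t)$ and $g_t=\omega_1\cdots\omega_t$. Let $\cF_t$ be generated by the past and $T_t$. We assume:
\begin{itemize}
\item[(A1)] $\cA$ generates a discrete Zariski dense subgroup,
and distinct words of equal length have distinct products, even up to sign.
\item[(A2)] $\sigma_k(g_t)/\sigma_{k-1}(g_t)\lesssim e^{-ct}$ for $1\le k\le\min(r,n-1)$, with $c>0$.
\end{itemize}
By \cite{BG}, (A2) gives flags $\xi_1\subset\cdots\subset\xi_r\subset V$ and $F_1\subset\cdots\subset F_r\subset V^*$,
depending continuously on the future and on the past respectively.
They satisfy $\xi_k(\omega)=g_t\xi_k(\vartheta^t\omega)$ and $F_k(\omega)g_t=F_k(\vartheta^t\omega)$.
The pairing of $F_k$ with $\xi_k$ is uniformly nondegenerate, and $g_t$ expands volume on $F_k$ by $\asymp\|\wedge^kg_t\|$.
In setting (a) these subspaces are totally isotropic, and we also assume:
\begin{itemize}
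\item[(A3)] There are $f\in V^*$ and vectors $e(\omega)\in\xi_1(\omega)$ with $f(e(\omega))=1$ and $f(ge(\omega))>0$ for $g\in\cA$,
such that $B(e(\omega),e(\omega'))<0$ whenever $\omega_1\ne\omega_1'$.
\end{itemize}
The law $\nu$ of $\xi_1$ is the {\em Furstenberg measure}.
Let $\lambda_i=\lim\frac1t\log\sigma_i(g_t)$ and $\chi_i=\lambda_0-\lambda_i$.

\begin{thm}\label{measure}
Under these assumptions, $\dim\nu$ is the largest $s\le n-1$ such that
$\chi_1+\cdots+\chi_k+(s-k)\chi_{k+1}\le h$, where $k<s\le k+1$.
\end{thm}

\subsection{Coordinates}
Matrix indices start at $0$. Choose, measurably in the past, orthonormal forms $f_0,\ldots,f_{r-1}$ whose first $k$ members span $F_k$.
They define $\Pi(\omega):V\to\R^r$, and
$$\Pi(\omega)g_t=N_td_t\,\Pi(\vartheta^t\omega).$$
Here $N_t$ is lower unipotent, $d_t$ is a diagonal cocycle with $|d_{t,i}|\asymp\sigma_i(g_t)$, and both are $\cF_t$-measurable.
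Let $u(\omega)$ be the lower unipotent matrix whose first $k$ columns span $\Pi\xi_k$ for each $k$. It is bounded, and
\begin{equation}\label{cocycle}
u(\omega)=N_t\,d_t\,u(\vartheta^t\omega)\,d_t^{-1}.
\end{equation}
In particular $N_t\to u(\omega)$ uniformly. We use the coordinates
$$x_l=u_{l0}=f_l(\xi_1)/f_0(\xi_1),\qquad\tau_i=u_{i+1,i}.$$
For a coordinate $z=u_{li}$, put $r_z(t)=|d_{t,l}/d_{t,i}|$ and $\chi_z=\lambda_i-\lambda_l$.

A {\em system} is a random vector $Y=(x_1,\ldots,x_j,\tau_J)$, where $0\le j\le m$, $J\subset\{j+1,\ldots,m-1\}$ and $\tau_J=(\tau_i)_{i\in J}$.
Its {\em blocks} are $(x_1,\ldots,x_j)$, if $j\ge1$, and the individual $\tau_i$. The last coordinate of a block is {\em terminal}.
Deleting a terminal coordinate $z$ leaves a system $Y'$, and repeated deletions give the {\em subsystems}. By \eqref{cocycle},
\begin{equation}\label{affine}
z(\omega)=\pm r_z(t)\,z(\vartheta^t\omega)+\ell_t(Y'(\omega)),
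\end{equation}
where $\ell_t$ is an $\cF_t$-measurable affine function of the other coordinates in the block of $z$, with bounded coefficients.

\subsection{Entropy}
All laws, entropies $H$ and mutual informations $I$ are conditioned on the past.
We write $[Z]_a$ for the dyadic cube of side $2^{-\lfloor a/\log2\rfloor}\asymp e^{-a}$ containing $Z$.
Put $h(Y)=H(\omega_1|Y)$. Given $\cF_t$, the vectors $Y(\omega)$ and $Y(\vartheta^t\omega)$ determine each other. Hence
\begin{equation}\label{chain}
\PP(T_t|Y)=\prod_{k<t}\PP(\omega_1|Y)\circ\vartheta^k,\qquad H(T_t|Y)=t\,h(Y).
\end{equation}
The next lemma is a Ledrappier--Young formula; compare \cite{R1,LL}.

\begin{lem}\label{ly}
Let $z$ be terminal in $Y=(Y',z)$, and let $\eta_\omega$ be the conditional law of $z$ given $Y'$. As $a\to\infty$,
$$\frac1aH(\eta_\omega,[\,\cdot\,]_a)\longrightarrow\gamma(z|Y'):=\frac{h(Y')-h(Y)}{\chi_z}\qquad\text{in }L^1(\PP).$$
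\end{lem}
\begin{proof}
Let $\PP_\omega$ be $\PP$ conditioned on the past and $Y'$, and let $t=\lfloor a/\chi_z\rfloor$. Under $\PP_\omega$,
$$H([z]_a)=H([z]_a|T_t)+\sum_{k<t}I([z]_a;\omega_{k+1}|T_k).$$
The first term is $o(a)$ in $L^1$ by \eqref{affine}.
Let $\iota(\omega)$ be the mutual information of $z$ and $\omega_1$ under $\PP_\omega$, so that $\EE\iota=h(Y')-h(Y)$.
If $z$ is replaced by its cell in a partition of mesh $\delta$, this information tends to $\iota(\omega)$ as $\delta\to0$, uniformly in the partition.
To see this, approximate the functions $\PP_\omega(\omega_1=g|z)$ in $L^1$ by continuous ones.

Given $T_k$, the law of $\vartheta^k\omega$ is $\PP_{\vartheta^k\omega}$,
and $[z]_a$ is the cell of $z(\vartheta^k\omega)$ in a partition of mesh $\asymp e^{-a}/r_z(k)$.
For $k\le(1-\epsilon)t$ this mesh tends to $0$ in probability.
So the sum equals the $\PP_\omega$-expectation of $\sum_{k<t}\iota\circ\vartheta^k$, up to $o(t)$ in $L^1$.
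The ergodic theorem finishes the proof.
\end{proof}

In particular $0\le\gamma(z|Y')\le1$. Define the {\em defect} by
$$\varrho(Y)=\sum_{z\in Y}\chi_z-h+h(Y),\qquad\text{so that}\qquad\varrho(Y)=\varrho(Y')+(1-\gamma(z|Y'))\chi_z.$$
We call $Y$ {\em full} if $\varrho(Y)=0$. Then all its subsystems are full, and all the corresponding numbers $\gamma$ equal $1$.

\begin{prop}\label{key}
Every system $Y$ with $h(Y)>0$ is full.
\end{prop}

\begin{proof}[Proof of Theorem \ref{measure}, assuming Proposition \ref{key}]
The Furstenberg measure of a finitely supported, strongly irreducible and proximal walk is exact dimensional \cite{R1}.
So $\dim\nu=\lim\frac1aH([\xi_1]_a)$.
Given $T_t$, the point $\xi_1$ lies in a box with sides $\asymp\sigma_l(g_t)/\sigma_0(g_t)$.
Taking $a=t\chi_{k+1}$ gives $\dim\nu\le k+(h-\chi_1-\cdots-\chi_k)/\chi_{k+1}$, which is the upper bound.

Put $\gamma_j=\gamma(x_j|x_1,\ldots,x_{j-1})$. By Proposition \ref{key}, for each $j\le m$,
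either $\gamma_1=\cdots=\gamma_j=1$ or $h=\sum_{l\le j}\gamma_l\chi_l$.
The chain rule and Lemma \ref{ly} give $\dim\nu\ge\sum\gamma_j$. This settles setting (b).

In setting (a), let $K\subset V$ correspond to $F_r$ under $B$.
If $p>q$, add bounded forms $f_l=B(e_l,\cdot)$, $q\le l<p$, where the $e_l$ give an orthonormal basis of $K^\perp/K$.
The cocycle acts isometrically on this quotient.
So, for all $p$ and $q$, the vector $z=(f_l(\xi_1)/f_0(\xi_1))_{m<l<p}$ satisfies \eqref{affine}
over $(x_1,\ldots,x_m)$, with an orthogonal matrix in place of the sign.
Its exponent is $\chi_{m+1}=\cdots=\chi_{p-1}$, and Lemma \ref{ly} applies with the same proof, giving a number $\gamma\le p-1-m$.

The form $B$ is negative semidefinite on the common kernel of $f_0,\ldots,f_{p-1}$.
Also $f_0$ has a constant sign on the vectors $e(\omega)$, being up to sign a normalized limit of $f\omega_{-t}\cdots\omega_0$.
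So two futures with the same $(x_1,\ldots,x_m,z)$ have $B(e(\omega),e(\omega'))\ge0$, and $\omega_1=\omega_1'$ by (A3).
Thus $h=\sum_{j\le m}\gamma_j\chi_j+\gamma\chi_{m+1}$ and $\dim\nu\ge\sum\gamma_j+\gamma$.
If $\gamma>0$ then all $\gamma_j=1$, so the lower bound follows.
\end{proof}

\subsection{The induction}
We prove Proposition \ref{key} by induction on the number of coordinates.
Let $Y=(X,\tau_J)$ with $X=(x_1,\ldots,x_j)$ and $h(Y)>0$. Then all proper subsystems are full.
For $0\le l\le j$, let $L_l\subset\R^{j+1}$ be spanned by the columns $0,\ldots,l$ of the upper left $(j+1)\times(j+1)$ corner of $u$.
We say that $L_l$ is {\em determined} if it is a function of the past and $Y$. Clearly $L_0$ and $L_j$ are determined.

\begin{lem}\label{atoms}
If $L_l$ is not determined, its conditional law given $Y$ almost surely has no atoms.
\end{lem}
\begin{proof}
Formula \eqref{chain} also holds for $Z=(Y,L_l)$.
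If $h(Z)=h(Y)$, then $L_l$ is conditionally independent of every $T_t$, so it is determined.
Otherwise $\PP(T_t|Z)/\PP(T_t|Y)\to\infty$ almost surely by the ergodic theorem,
whereas on an atom of mass $a$ this ratio is at most $1/a$.
\end{proof}

\section{A proof of Proposition \ref{key} : the case of an undetermined flag}\label{undetermined}

Suppose that $L_{i-1}$ is not determined while $L_i,\ldots,L_j$ are. Then $2\le i\le j$.
In this section everything is conditioned on $\tau_J$ as well as the past, and matrices are replaced by their upper left $(j+1)\times(j+1)$ corners.
``Typically'' means with probability tending to $1$ as $t\to\infty$.
Put $T=T_t$ and $\gamma=\gamma(x_j|x_1,\ldots,x_{j-1},\tau_J)$. By \eqref{chain} and Lemma \ref{ly},
\begin{equation}\label{info}
I(X;T)=t(\chi_1+\cdots+\chi_{j-1}+\gamma\chi_j),\qquad H([X]_{at})\ge(j-1+\gamma)at-o(t).
\end{equation}
Typically $X$ lies in the box
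$$\mathsf R(T)=\{X:\ |(N_t^{-1}(1,X))_l|\le e^{-t\chi_l+o(t)}\text{ for }1\le l\le j\}.$$
For $a\in\{\chi_{j-1},\chi_j\}$, this box meets at most $\exp(t\sum_{l<j}(a-\chi_l)+o(t))$ cubes of side $e^{-at}$.
Subtracting this exponent from the second formula of \eqref{info} gives the following.

\begin{lem}\label{coupling}
Let $X''$ and $T'$ have the laws of $X$ and $T$, and be coupled so that typically $X''\in\mathsf R(T')$.
Then, for $a\in\{\chi_{j-1},\chi_j\}$,
$$I([X'']_{at};T')\ge t(\chi_1+\cdots+\chi_{j-1}+\gamma a)-o(t).$$
\end{lem}

Let $\omega'$ be a conditionally independent copy of $\omega$ given the past and $Y$. Primes refer to $\omega'$.
By Lemma \ref{atoms}, $L_{i-1}\ne L_{i-1}'$ almost surely.

\subsection{The case $i=j$}
Put $Z=[X]_{t\chi_{j-1}}$, $Z^*=[X]_{t\chi_j}$ and $b=\chi_j-\chi_{j-1}>0$. By \eqref{info} and Lemma \ref{coupling},
$$I(X;T'|Z)=I(X;T')-I(Z;T')\le\gamma bt+o(t).$$
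Also
$$H(Z^*|Z,T)\ge H(Z^*)-I(X;T)-H(Z|T)\ge(j-1)bt-o(t).$$
The boxes $\mathsf R(T)$ and $\mathsf R(T')$ lie in slabs of thickness $e^{-t\chi_j+o(t)}$.
Their angle tends to a nonzero limit, since $L_{j-1}\ne L_{j-1}'$.
Hence $H(Z^*|Z,T,T')\le(j-2)bt+o(t)$. As $T$ and $T'$ are independent given $X$,
$$I(X;T'|Z)=I(X,T;T'|Z)\ge I(Z^*;T'|Z,T)\ge bt-o(t).$$
Thus $\gamma=1$, and $Y$ is full.

\subsection{The case $i<j$}
We show that this case does not occur. Let $\cG$ be generated by $\cF_t$, $\tau_J$ and $x_1,\ldots,x_{i-1}$.
The word $T'$ will reveal many digits of $\tau_i(\vartheta^t\omega)$, although it carries almost no information on $\omega$ beyond $\cG$.

Put $v=u(\omega)^{-1}u(\omega')$. Since $L_l=L_l'$ for $l\ge i$, the rows of $v$ of index greater than $i$ are those of the identity.
Since $L_{i-1}\ne L'_{i-1}$, we have $v_{il}\ne0$ for some $l<i$. By \eqref{cocycle},
\begin{equation}\label{theta}
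\Theta:=N_t^{-1}N_t'=\bigl(d_tu(\vartheta^t\omega)d_t^{-1}\bigr)\,v\,\bigl(d_t'u(\vartheta^t\omega')^{-1}d_t'^{-1}\bigr).
\end{equation}
Multiplying out the column $l$, we find $\Theta_{il}=v_{il}+o(1)$ and
$$\Theta_{i+1,l}=\frac{d_{t,i+1}}{d_{t,i}}\,\tau_i(\vartheta^t\omega)\,\Theta_{il}
+O\left(\left|\frac{d_{t,i+1}}{d_{t,i-1}}\right|+\left|\frac{d'_{t,i+1}}{d'_{t,i-1}}\right|\right).$$
So typically $T$, $T'$ and the index $l$ determine $\tau_i(\vartheta^t\omega)$ up to $e^{-ct+o(t)}$, where $c=\lambda_{i-1}-\lambda_i>0$. Thus
\begin{equation}\label{reveal}
H([\tau_i\circ\vartheta^t]_{ct}\,|\,\cG,T')=o(t).
\end{equation}

Next, resample $\omega$ given $\cG$, independently of $(\omega,\omega')$, and let $X''$ be the resulting value of $X$.
Then $(0,X''-X)=N_ty$, where $y_l=0$ for $l<i$, and typically $|y_l|\le e^{-t\chi_l+o(t)}$ for $l\ge i$.
The matrix $v$ fixes such vectors, and the inverses of the two outer factors in \eqref{theta} preserve these bounds.
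Since $N_t'^{-1}(1,X'')=N_t'^{-1}(1,X)+\Theta^{-1}y$, typically $X''\in\mathsf R(T')$. By Lemma \ref{coupling},
$$I(\cG;T')\ge I(X'';T')\ge I(X;T')-o(t)=I(\omega;T')-o(t).$$
Hence $I(\omega;T'|\cG)=o(t)$, and \eqref{reveal} gives $H([\tau_i\circ\vartheta^t]_{ct}|\cG)=o(t)$.
By stationarity and Lemma \ref{ly}, $\gamma(\tau_i|x_1,\ldots,x_{i-1},\tau_J)=0$.

Therefore the system $Y_1=(x_1,\ldots,x_{i-1},\tau_{J\cup\{i\}})$ is not full, while
$$h(Y_1)=h(x_1,\ldots,x_{i-1},\tau_J)\ge h(Y)>0.$$
It has fewer coordinates than $Y$, which contradicts the inductive hypothesis.

\section{A proof of Proposition \ref{key} : the case of a determined flag}\label{determined}

Suppose now that all $L_l$ are determined. We again condition on the past only. Put $\varrho=\varrho(Y)$.
We first show that the law of $Y$ is almost invariant under small translations at many scales, and then that this forces $\varrho=0$.

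For a block $\beta$, let $z_\beta$ be its terminal coordinate and $\chi_\beta=\chi_{z_\beta}$. Let $\beta(z)$ be the block of a coordinate $z$.
Let $\sH^\beta(\omega)$ be the hyperplane $L_{j-1}\cap(\{0\}\times\R^j)$ for the block $X$, and $\{0\}$ for a block $\tau_i$. Put
$$|y|_k=\max_\beta e^{k\chi_\beta}\|y^\beta\|,\qquad\cD_k(y)=([y^\beta]_{k\chi_\beta})_\beta,\qquad\kappa=\sum_z\chi_{\beta(z)}.$$
For probability measures, let $\mathsf d_k(\mu,\mu')$ be the infimum of $\EE\min(1,|y-y'|_k)$ over all couplings.

Lemma \ref{ly} and the chain rule give $H(\cD_t(Y))\ge t(\kappa-\varrho)-o(t)$. On the other hand,
\begin{equation}\label{box}
I(T_t;Y)=t\Bigl(\sum\chi_z-\varrho\Bigr),\qquad H(\cD_t(Y)|T_t)\le t\Bigl(\kappa-\sum\chi_z\Bigr)+o(t).
\end{equation}
Therefore
\begin{equation}\label{total}
H(\cD_t(Y))=t(\kappa-\varrho)+o(t).
\end{equation}

\subsection{Almost invariance}
Each block has the form $Y^\beta=(u_{li})_{i<l\le i'}$.
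Let $\Pi^\beta$ be the linear map on $\wedge^{i+1}V$ with rows $f_0\wedge\cdots\wedge f_{i-1}\wedge f_l$, $i\le l\le i'$.
If $\hat\xi$ spans $\wedge^{i+1}\xi_{i+1}$, then $\Pi^\beta\hat\xi$ is proportional to $(1,Y^\beta)$.
Let $\mathbb A^\beta$ be the group of invertible lower triangular matrices indexed by $i,\ldots,i'$ with first entry $1$.
It acts affinely on the values of $Y^\beta$.

A {\em parameter} for $\beta$ is a map $P=A\Pi^\beta$, where $A$ lies in a fixed compact subset of $\mathbb A^\beta$
and the frame $\Pi$ is adapted to some past. Its first row $P_i$ has norm $1$.
It defines the function $\phi_P=(P_l\hat\xi/P_i\hat\xi)_{l>i}=AY^\beta$ of the future.

\begin{lem}\label{transverse}
There is $c>0$ such that any sufficiently close parameters $P=A\Pi^\beta$ and $P'$ satisfy
$\mathrm{dist}(\phi_{P'}-\phi_P,A\sH^\beta)\ge c\|P'-P\|$ on a set of futures of probability at least $c$.
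\end{lem}
\begin{proof}
Otherwise, by compactness, we get a parameter $P$ and a limit $U\ne0$ of normalized differences
such that the derivative of $\phi_P$ in the direction $U$ lies in $A\sH^\beta$ for every future.
Since first rows have norm $1$, the row $U_i$ is perpendicular to $P_i$. It therefore suffices to prove $U\in\R P$.

The flags $(\xi_1,\ldots,\xi_{m+1})$ form an $\cA$-invariant set,
so they are Zariski dense among all such flags (isotropic ones in setting (a)).
For a block $\tau_i$, our condition says that $U\hat\xi\in\R P\hat\xi$.
For the block $X$, it says that $U\xi_1\subset P\xi_j$.
Written as the vanishing of a determinant, this extends to all flags.
Now $P$ is an isomorphism on $\xi_{j+1}(\omega)$. Varying $\xi_j$ between $\xi_1(\omega)$ and $\xi_{j+1}(\omega)$, we again get $U\hat\xi\in\R P\hat\xi$.

Hence $U_iP_l=U_lP_i$ on the complex (isotropic) Grassmannian of $(i+1)$-planes, which spans $\wedge^{i+1}V_{\mathbb C}$.
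As $i+1\le m$, its Picard group is generated by the Pl\"ucker bundle. So every hyperplane section is reduced and irreducible.
Since $P_l$ and $P_i$ are not proportional for $l>i$, we obtain $U_i\in\R P_i$, and then $U\in\R P$.
\end{proof}

\begin{lem}\label{separation}
Let $1\le k\le m$. There is $C$ such that, with probability tending to $1$,
the lines $(\wedge^kF_k)g$ given by distinct words $g$ of length $t$ are $e^{-Ct}$-separated.
\end{lem}
\begin{proof}
Let $\hat f$ be a unit vector in $\wedge^kF_k$. For distinct words $g,g'$, put $M=\wedge^k(gg'^{-1})$.
Then $\|M\|\le e^{O(t)}$, and by (A1) the distance from $M$ to the scalars is $\gtrsim1$.
If the two lines are $e^{-Ct}$-close, then $\|\hat f(M-\lambda)\|\le e^{-Ct+O(t)}$ for some real $\lambda$, and $|\det(M-\lambda)|$ has a bound of the same form.
So $\|\hat f(M-\lambda')\|\le e^{-C't}$ for the real part $\lambda'$ of some eigenvalue, where $C'\to\infty$ with $C$.
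Thus $\hat f$ is within $O(e^{-C't})$ of one of boundedly many hyperplanes.
By Guivarc'h's regularity theorem \cite[Chapter 14]{BQ}, the stationary law of $\hat f$ gives mass $O(\delta^{c})$
to the $\delta$-neighbourhood of any hyperplane, for some $c>0$. Now sum over the pairs of words.
\end{proof}

For a stopping time $\st$, let $\mu_\st$ be the law of $Y$ given $\cF_\st$.

\begin{lem}\label{invariance}
There is $c>0$ such that for every $\epsilon>0$ there is $K$ with
$$\limsup_{N\to\infty}\frac1N\sum_{k<N}\PP(\Omega_k)\ge c.$$
Here $\Omega_k\in\cF_K$ is the event that there are a vector $v$ and a block $\beta$ with
$$|v|_k\le1/c,\qquad\mathsf d_k(\mu_K,\mu_K+v)\le\epsilon,\qquad\mathrm{dist}(v^\beta,\sH^\beta)\ge ce^{-k\chi_\beta},$$
the last inequality holding on the whole atom of $\cF_K$.
\end{lem}
\begin{proof}
Put $T=T_t$. By \eqref{cocycle}, $Y(\omega)=A_tY(\vartheta^t\omega)$ for an $\cF_t$-measurable $A_t\in\prod\mathbb A^\beta$.
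Its component in a block is the principal submatrix, with indices $i,\ldots,i'$, of
\begin{equation}\label{At}
u(\omega)\,(d_t/d_{t,i})\,u(\vartheta^t\omega)^{-1}.
\end{equation}
Fix a maximal $1$-separated set in $\prod\mathbb A^\beta$ for a proper left invariant metric, and let $\mathsf C$ be a point of it nearest to $A_t$.
Because the flag is determined, $Y$ determines the relevant submatrices of the first factor in \eqref{At}.
The second factor takes polynomially many values up to bounded error, and the third is bounded.
So $H(\mathsf C|Y)=O(\log t)$.
Also, the second estimate of \eqref{box} holds with $\mathsf C$ in place of $T$.
With \eqref{total}, this gives $I(\mathsf C;Y)\ge I(T;Y)-o(t)$. Consequently
\begin{equation}\label{hidden}
H(T|\mathsf C)\ge t\,h(Y)-o(t),\qquad I(T;Y|\mathsf C)=o(t).
\end{equation}

Consider the $\cF_t$-measurable parameters $P^\beta=(\mathsf C^{-1}A_t)^\beta\,\Pi^\beta(\vartheta^t\omega)$.
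Then $\mathsf C^{-1}Y=\phi_P$, evaluated at the future of $\vartheta^t\omega$, which is independent of $\cF_t$.
We apply the notation $|\cdot|_k$ and $\cD_k$ also to $P=(P^\beta)$.
By Lemma \ref{separation}, there is an integer $C_1$ such that for $N=C_1t$ the cell $\cD_N(P)$ determines $T$, for most pasts.
So for fixed $K_0$, the average of $H(\cD_{k+K_0}(P)|\cD_k(P),\mathsf C)$ over $k<N$ is at least $K_0h(Y)/C_1-o(1)$.

Let $P'$ be an independent resampling of $P$ given $\cD_k(P)$ and $\mathsf C$.
The last entropy is at most $O(1)+O(K_0)\PP(|P-P'|_{k+K_0}>1)$. Fix $K_0$ large.
Then with probability $\gtrsim1$, on average over $k<N$, some block has $\|P^\beta-P'^\beta\|\gtrsim e^{-k\chi_\beta}$.
We always have $|P-P'|_k\lesssim1$. By Lemma \ref{transverse}, with average probability $\gtrsim1$ the vector $v=\phi_{P'}-\phi_P$ satisfies
\begin{equation}\label{vector}
|v|_k\lesssim1,\qquad\mathrm{dist}\bigl(v^\beta,(\mathsf C^{-1}A_t)^\beta\sH^\beta(\vartheta^t\omega)\bigr)\gtrsim e^{-k\chi_\beta}\ \text{ for some }\beta.
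\end{equation}
None of these constants depends on $\epsilon$.

Now fix a large $K$, and put $\mathsf w=(\omega_{t+1},\ldots,\omega_{t+K})$. By \eqref{hidden} and the chain rule,
$$\sum_{k<N}I(\cD_{k+K}(P);Y\,|\,\cD_k(P),\mathsf C,\mathsf w)\le K\,I(T;Y|\mathsf C,\mathsf w)=o(t).$$
Condition on $\mathsf C$ and $\mathsf w$. By Pinsker's inequality, with average probability $1-o(1)$,
the laws of $\mathsf C^{-1}Y$ over the cells $\cD_{k+K}(P)$ and $\cD_{k+K}(P')$ are $o(1)$-close in total variation.
Indeed, both are close to the law over $\cD_k(P)$.
These two laws are within $o_K(1)$, in $\mathsf d_k$, of the laws of $\phi_P$ and $\phi_{P'}$ given $\mathsf w$.
Here $o_K(1)$ tends to $0$ uniformly as $K\to\infty$.
By continuity of $\xi$, once $\mathsf w$ is fixed, $v$ varies by $o_K(1)$ in the norm $|\cdot|_k$, and $\sH^\beta(\vartheta^t\omega)$ varies by $o_K(1)$.
So the law of $\phi_P$ given $\mathsf w$ is almost invariant under a fixed vector satisfying \eqref{vector}.

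Applying the bounded map $A_t^{-1}\mathsf C$, we obtain $\vartheta^t\omega\in\Omega_k$ with average probability $\gtrsim1$.
The lemma follows by stationarity.
\end{proof}

\subsection{Local entropy}
For a grid $\cD$ refining a grid $\cD'$, with $\mathcal N$ cells in each cell of $\cD'$,
call $\log\mathcal N-H(\mu,\cD|\cD')$ the {\em deficiency} of $\mu$ between them.
It is nonnegative, convex in $\mu$, and additive over successive refinements.
Let $\sD_{k,L}(\mu)$ be the deficiency between $\cD_k$ and $\cD_{k-L}$. It changes by $O(1)$ under translation of $\mu$.
It also changes by $O(1)$ if $\mu$ is replaced by $\mu'$ with $\mathsf d_k(\mu,\mu')\le1/L$:
in a good coupling, the cells of $y$ and $y'$ determine each other up to $O(1)$ choices, outside an event of probability $O(1/L)$.
Below, implied constants do not depend on $k$, $K$, $L$, and $k$ is large in terms of $K$ and $L$.

Define stopping times $t_z(k)=\min\{t:r_z(t)<e^{-k\chi_{\beta(z)}}\}$.
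By (A2) and the cocycle property, $t_z(k)\asymp k$, each value is taken for $O(1)$ indices $k$, and $r_z(t_z(k))\asymp e^{-k\chi_{\beta(z)}}$.
On subsystems we use the grids induced by $\cD_k$.

\begin{lem}\label{local}
There are random variables $e_{k,L}\ge0$ with $\limsup_N\frac1N\sum_{L\le k<N}\EE e_{k,L}=o(L)$ and the following property.
Let $Y_1$ be $Y$ or a subsystem, and let $\st\le\min_{z\in Y_1}t_z(k-L)$ be a stopping time.
Then the law $\mu$ of $Y_1$ given $\cF_\st$ satisfies
$$\sD_{k,L}(\mu)\le L\varrho(Y_1)+\EE(e_{k,L}|\cF_\st).$$
\end{lem}
\begin{proof}
Let $\epsilon_L(\omega)$ be a large constant plus the sum of the errors
$$\bigl|H(\eta_\omega,[\,\cdot\,]_{L\chi_{\beta(z)}})-\gamma(z|Y')L\chi_{\beta(z)}\bigr|$$
over all the systems $(Y',z)$ in question. By Lemma \ref{ly}, $\EE\epsilon_L=o(L)$.
Put $e_{k,L}=\sum_z\epsilon_L(\vartheta^{t_z(k-L)}\omega)$.
Then $\sum_{k<N}e_{k,L}\lesssim\sum_{t\lesssim N}\epsilon_L\circ\vartheta^t$, which gives the bound on the average.

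We argue by induction on $Y_1$. By convexity we may suppose that $\st=\min_{z\in Y_1}t_z(k-L)$.
By (A2), the minimum is attained at a terminal coordinate $z$ of $Y_1=(Y',z)$.
By \eqref{affine}, given $\cF_\st$, the cell $\cD_{k-L}(Y')$ determines $\cD_{k-L}(z)$ up to $O(1)$ choices. So, given $\cF_\st$,
$$H(\cD_k(Y_1)|\cD_{k-L}(Y_1))\ge H(\cD_k(Y')|\cD_{k-L}(Y'))+H(\cD_k(z)|Y')-O(1).$$
Up to $O(1)$, the last entropy is the conditional mean of $H(\eta_{\vartheta^\st\omega},[\,\cdot\,]_{L\chi_{\beta(z)}})$.
We have $\varrho(Y')=0$ and $(1-\gamma(z|Y'))\chi_{\beta(z)}=\varrho(Y_1)$, where both sides vanish unless $Y_1=Y$.
The inductive hypothesis for $Y'$ now gives the claim.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{key}]
Fix a large $L$. Choose a power of two $M$ and an integer $L'\asymp L$ such that the grid $M\cD_k$
is coarser than $\cD_{k-L}$ and finer than $\cD_{k-L'}$.
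Apply Lemma \ref{invariance} with $\epsilon=1/(LM)$. By Lemma \ref{local}, we always have
\begin{equation}\label{always}
\sD_{k,L}(\mu_K)\le L\varrho+\EE(e_{k,L}|\cF_K).
\end{equation}
We improve this on $\Omega_k$. Take $v$ and $\beta$ from its definition, and let $\theta$ be uniform on $\{0,v,\ldots,(M-1)v\}$.
Then $\mathsf d_k(\mu_K,\mu_K*\theta)\le1/L$, so $\sD_{k,L}(\mu_K)\le\sD_{k,L}(\mu_K*\theta)+O(1)$.

Let $\st_0=\min_zt_z(k-L')$, and let $\mathcal R\in\cF_{\st_0}$ be the event that
$$r_z(\st_0)\ge e^{\sqrt k/2}\,e^{-k\chi_{\beta(z)}}\qquad\text{for all }z\ne z_\beta.$$
By (A2), it occurs whenever $r_{z_\beta}(k)<e^{-k\chi_\beta}$ and $r_z(k)\ge e^{\sqrt k}e^{-k\chi_{\beta(z)}}$ for all $z\ne z_\beta$.
For nonterminal $z$, this inequality holds with probability tending to $1$, since $\chi_z<\chi_{\beta(z)}$.
For terminal $z$, the numbers $\log r_z(k)$ are, up to $O(1)$, linearly independent linear forms in the Cartan projection of $g_k$.
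The Cartan projection of a finitely supported Zariski dense walk satisfies a central limit theorem
with nondegenerate covariance \cite[Chapter 13]{BQ}.
Hence $\PP(\mathcal R|\cF_K)\ge p_0>0$ for large $k$, where $p_0$ does not depend on $K$ and $L$.

Put $\st=t_{z_\beta}(k)$ on $\mathcal R$, and $\st=\st_0$ elsewhere. Off $\mathcal R$, convexity and Lemma \ref{local} give
$$\sD_{k,L}(\mu_\st*\theta)\le L\varrho+\EE(e_{k,L}|\cF_\st)+O(1).$$
On $\mathcal R$, we have $\st=\st_0+O(L')$, so $\st\le t_z(k-L')$ for every $z\ne z_\beta$.
Write $Y=(Y',z_\beta)$ and let $\mu'_\st$ be the law of $Y'$ given $\cF_\st$.
By \eqref{affine}, $\mu_\st$ lies within $O(1)$, in the norm $|\cdot|_k$, of the hyperplane $z_\beta=\ell_\st(Y')$.
In the block $\beta$ its direction tends to $\sH^\beta$, so $v$ is uniformly transverse to it.
Therefore the cell $\cD_k(Y+lv)$ determines $l$ and $\cD_k(Y')$ up to $O(1)$ choices. Thus
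$$H(\mu_\st*\theta,\cD_k)\ge H(\mu'_\st,\cD_k)+\log M-O(1),\qquad H(\mu_\st*\theta,M\cD_k)\le H(\mu'_\st,M\cD_k)+O(1).$$
So the deficiency of $\mu_\st*\theta$ between $\cD_k$ and $M\cD_k$ is at most that of $\mu'_\st$, up to $O(1)$.
Since $Y'$ is full, Lemma \ref{local} gives, on $\mathcal R$,
$$\sD_{k,L}(\mu_\st*\theta)\le\sD_{k,L'}(\mu'_\st)+O(1)\le\EE(e_{k,L'}|\cF_\st)+O(1).$$
By convexity we conclude that, on $\Omega_k$,
\begin{equation}\label{better}
\sD_{k,L}(\mu_K)\le(1-p_0)L\varrho+\EE(e_{k,L}+e_{k,L'}|\cF_K)+O(1).
\end{equation}

By \eqref{total} and telescoping, the average of $\EE\sD_{k,L}(\mu_K)$ over $k<N$ tends to $L\varrho$.
Averaging \eqref{always} and \eqref{better} therefore gives
$$L\varrho\le(1-cp_0)L\varrho+o(L).$$
Letting $L\to\infty$, we get $\varrho=0$. This proves Proposition \ref{key}, and with it Theorem \ref{measure}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{anosov} : the lower bound}\label{lower}

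It remains to find sets $\cA\subset\Gamma$ whose Furstenberg measures have dimension close to $s(\Gamma)$.
Variational principles of this kind appear in \cite{JLPX,MS}.
Put $\rho(g)=\sigma_1(g)/\sigma_0(g)$, and call $\{g\in\cS_\epsilon:e^{-l-1}<\rho(g)\le e^{-l}\}$ the $l$-th {\em shell}.
Let $s<s'<s(\Gamma)$. Since $\varphi^{s'}\le\varphi^s\rho^{s'-s}$, Lemma \ref{ams} gives
\begin{equation}\label{shells}
\sum_{l\ge0}e^{-l(s'-s)}\sum_{g\text{ in the $l$-th shell}}\varphi^s(g)=\infty.
\end{equation}

\subsection{Coxeter groups}
Form $\cS_\epsilon$ from the element $g_0$ of Lemma \ref{extremal}, with $r'=r$, and put $y_0=g_0^+$.
Given a neighbourhood $U$ of $y_0$ in $E$, say that $g$ and $g'$ {\em overlap} if $B(gy,g'y')=0$ for some $y,y'\in U$.

\begin{lem}\label{overlap}
There are a closed neighbourhood $U$ and a small $\epsilon>0$ such that $\cS_\epsilon\cdot U\subset U$,
and $g^{-1}g'$ takes finitely many values as $(g,g')$ runs over all overlapping pairs lying in a common shell.
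\end{lem}
\begin{proof}
By Zariski density, $E$ contains a basis $y_1,\ldots,y_n$ of $V$ outside $\ker\pi_1$.
Fix a compact neighbourhood $U_0$ of $y_0$ in $E$ missing $\ker\pi_1$.
For small $\epsilon$ and $g\in\cS_\epsilon$, we have $\|gy\|\asymp\|g\|$ on $U_0\cup\{y_1,\ldots,y_n\}$.
Also $\|g\cdot y-g\cdot y'\|\asymp\|gy\wedge gy'\|/(\|gy\|\|gy'\|)$ on $E$.
So $g$ is $C\rho(g)$-Lipschitz on $U_0$, and $g\cdot\{y_1,\ldots,y_n\}$ has diameter at least $\rho(g)/C$, with $C$ independent of $\epsilon$.

Let $U_1\subset U_0$ be an open neighbourhood of $y_0$ of diameter less than $1/(3C^2)$.
By Lemma \ref{extremal} and compactness, we can choose $U$ so small that every chain $e_0\perp e_1\perp e_2\perp e_3$ in $E$
which starts in $U$ ends in $U_1$. Then choose $\epsilon$ with $\cS_\epsilon\cdot U\subset U$.

Suppose that $w=g^{-1}g'\to\infty$ along overlapping pairs in common shells, with $B(y,wy')=0$ and $y,y'\in U$.
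We may assume $\|g'\|\ge\|g\|$. Then $\|wy'\|\gtrsim1$ and $\|wy_i\|\gtrsim1$ for all $i$.
Passing to a subsequence and renumbering, we have $\|wy_1\|\to\infty$.
So $B(w\cdot y',w\cdot y_1)$ and $B(w\cdot y_1,w\cdot y_i)$ tend to $0$.
The limits of $y$, $w\cdot y'$, $w\cdot y_1$, $w\cdot y_i$ form a chain as above, so eventually $w\cdot y_i\in U_1$ for $1\le i\le n$.
Applying $g$, we get $\rho(g')\le\rho(g)/3$, which is impossible in a shell.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Section \ref{upper}, it suffices to prove $\dim_HE\ge s$ for $s<s(W)=s(\Gamma)$.
By Lemma \ref{overlap}, each shell splits into a bounded number of families without overlaps.
By \eqref{shells}, there are finite families $\cA_0\subset\cS_\epsilon$ without overlaps for which $\sum_{\cA_0}\varphi^s$ is arbitrarily large.

A Zariski dense subgroup of $G$ has a finitely generated Zariski dense subgroup \cite{Ti}.
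So there is a finite set $\mathcal H\subset\cS_\epsilon$ such that $\mathcal H\mathcal H^{-1}$ generates a Zariski dense group.
Choose $f\in\cS_\epsilon$ so that the points $gf\cdot y_0$, $g\in\mathcal H$, are distinct.
By Lemma \ref{extremal} they are pairwise nonorthogonal.
So for a fixed large $N$, distinct elements of
$$\cA=\mathcal Hfg_0^N\cA_0$$
do not overlap. All of them map $U$ into itself. This gives (A1), and Lemma \ref{ams} gives (A2).
The line $\xi_1(\omega)$ passes through $\omega_1\cdot U\subset E$. So (A3) holds for the form $|\cdot|_1$, and $\nu$ is supported on $E$.

Give $g\in\cA$ the probability $\varphi^s(g)/\mathcal Z$, where $\mathcal Z=\sum_\cA\varphi^s\asymp\sum_{\cA_0}\varphi^s$. By \eqref{mult},
$$\chi_1+\cdots+\chi_k+(s-k)\chi_{k+1}\le-\EE\log\varphi^s(\omega_1)+O(1)=h-\log\mathcal Z+O(1),$$
with constants independent of $\cA_0$. For large $\mathcal Z$, Theorem \ref{measure} gives $\dim_HE\ge\dim\nu\ge s$.
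\end{proof}

\subsection{Anosov groups}

\begin{proof}[Proof of Theorem \ref{anosov}]
The upper bound is in \cite{PSW}. By \cite{Be}, some $g_0\in\Gamma$ is proximal on all $\wedge^kV$.
Let $U$ be a small closed neighbourhood of its attracting full flag, and choose $\epsilon$ with $\cS_\epsilon U\subset U$.
Now say that $g$ and $g'$ overlap if $gU\cap g'U\ne\emptyset$.

Take orthonormal bases adapted to a flag in $U$ and to its image under $g\in\cS_\epsilon$.
In them $g$ is an upper triangular matrix $(b_{kl})$ with $|b_{kk}|\asymp\sigma_k(g)$.
The minor with rows $0,\ldots,k$ and columns $0,\ldots,k-1,l$ shows that $|b_{kl}|\lesssim|b_{kk}|$.
So if $g$ and $g'$ overlap and have comparable singular values, then $g^{-1}g'$ lies in a fixed finite set.
The Anosov property gives $\rho(g)\lesssim\|g\|^{-c}$ for some $c>0$.
Hence the $l$-th shell splits into polynomially many, in $l$, families without overlaps.
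By \eqref{shells}, we again find families $\cA_0$ with $\sum_{\cA_0}\varphi^s$ arbitrarily large.

The rest of the previous proof applies, with the attracting flag in place of $y_0$ and with the elements of $\mathcal H$ distinct up to sign.
Condition (A3) is not needed.
\end{proof}

We close with a remark on the scope of Theorem \ref{main}.

\begin{rem}
In signature $(n-1,1)$ we have $\varphi^s(w)=\|w\|^{-s}$ for $s\le n-2$,
and $\log\|w\|$ is the hyperbolic distance by which $w$ moves a base point.
So Theorem \ref{main} reduces there to Sullivan's formula for the set described in \cite{HMN}.
Nondegeneracy of $B$ was used for Zariski density and for \eqref{norm}. Degenerate forms are not treated here.
\end{rem}

\end{document}
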